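\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Cb}{\mathbb{C}_p^\flat}
\newcommand{\At}{\widetilde{A}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}
\newcommand{\HIw}{\mathrm{H}_{\mathrm{Iw}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Gal}{Gal}
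\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Iwasawa Cohomology of the False Tate Curve Extension]{Iwasawa Cohomology of the False Tate Curve Extension\\ and of Other $p$-adic Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $L$ be an infinite strictly arithmetically profinite extension of a $p$-adic field, such as the false Tate curve extension $\Qp(\mu_{p^\infty},p^{1/p^\infty})$. We compute the Iwasawa cohomology of $L$, with its Galois action, by an operator $\psi$ over the field of norms. We prove an explicit reciprocity law which expresses the dual exponentials for every de Rham representation as limits of residues at the uniformizers of the tower. For crystalline representations we identify the Iwasawa cohomology with a space of power series and prove interpolation formulas of Perrin-Riou type. None of this requires the Galois action on the field of norms to lift to characteristic zero.
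\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Fix a prime $p$ and a finite extension $K$ of $\Qp$. For a tower $L=\bigcup_m L_m$ of finite extensions of $K$ and a $\Zp$-representation $T$ of $G_K$, the Iwasawa cohomology groups are $\HIw^i(L,T)=\varprojlim_m\HH^i(L_m,T)$. We write $V=T[1/p]$, and $z_m$ for the component in $\HH^1(L_m,T)$ of a class $z$. The local part of cyclotomic Iwasawa theory rests on three results, which extend the theory of Coleman power series \cite{Col79}.

\begin{theorem}[Fontaine, Cherbonnier--Colmez, Perrin-Riou]\label{thm:cyc}
Let $L=K(\mu_{p^\infty})$.
\begin{enumerate}
\item $\HIw^1(L,T)$ is the $\psi=1$ part of the $(\varphi,\Gamma)$-module of $T$ (cf.\ \cite[Th\'eor\`eme II.1.3]{CC99}).
\item If $V$ is de Rham, the dual exponentials $\exp^*(z_n)$ are obtained by expanding the element attached to $z$ at the uniformizers $\zeta_{p^m}-1$ (cf.\ \cite[Th\'eor\`eme IV.2.1]{CC99}).
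\item If $K/\Qp$ is unramified and $V$ is crystalline, Iwasawa classes give series with coefficients in $\Dcris(V)$ that interpolate their dual exponentials and their Bloch--Kato logarithms (cf.\ \cite{PR94,Ber03}).
\end{enumerate}
\end{theorem}

Schneider and Venjakob \cite{ScV16} extended (1) to Lubin--Tate towers. There, analogues of (2) and (3) are known under an analyticity hypothesis on the representation (cf.\ \cite{BF17,SaV24}). These theories use a Cohen ring of the field of norms with commuting actions of a Frobenius and of $\Gamma=\Gal(L/K)$.

Non-commutative Iwasawa theory \cite{CFKSV05} calls for a version of Theorem \ref{thm:cyc} with $\Gamma$ non-abelian. Wang and Yuan \cite{WY22} raised this problem for the false Tate curve extension $\Qp(\mu_{p^\infty},p^{1/p^\infty})$, where the complex of Tavares Ribeiro \cite{TR11} computes Galois cohomology. They proposed to start from the field of norms and a norm-compatible system of uniformizers. Later Yuan \cite{Yua25} built two-variable period rings with an operator $\psi$ for this tower, and left open whether it computes Iwasawa cohomology. For division towers of formal groups, Kiyohara \cite{Kiy26} obtained an equivalence of categories over rings of higher dimension.

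The one-variable approach meets an obstruction. Berger \cite{Ber14} showed that a lift of finite height of the field of norms forces $\Gamma$ to be abelian. Recently Yuan \cite{Yua26} showed that the false Tate curve extension has no lift at all for $p\geq3$. In this article we prove analogues of all three parts of Theorem \ref{thm:cyc} in one variable, without a lift.

\subsection{Main results}
\noindent\textbf{Convention.} The extension $L/K$ is infinite and strictly arithmetically profinite in the sense of \cite{Win83}. By Sen's theorem \cite{Sen72}, this includes every infinite $p$-adic Lie extension with finite residue field. It also includes non-Galois towers such as $\Qp(p^{1/p^\infty})$. We put $H=G_L$ and $\Gamma=\operatorname{Aut}(L/K)$. Let $k$ be the residue field of $L$ and $W=W(k)$. We take for $L_0$ the maximal tamely ramified subextension, put $q_m=p^{j_m}=[L_m:L_0]$, and fix a norm-compatible system of uniformizers $\pi_m\in L_m$.

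Representations over $\Zp$ are finite free, and we put $T'=\operatorname{Hom}(T,\Zp(1))$ and $V'=T'[1/p]$. The pairing $T'\times T(-1)\to\Zp$ and its scalar extensions are written $[\ ,\ ]$. We fix a basis $\varepsilon=(\zeta_{p^m})$ of $\Zp(1)$, put $t=\log[\varepsilon]$, and identify $\DdR(V)$ with $\DdR(V(-1))$ by $t\otimes\varepsilon^{-1}$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$.
\medskip

Let $\calA$ be the $p$-adic completion of $W((X))$, with $\varphi(X)=X^p$. It is a Cohen ring of the field of norms, so $T|_H$ has an \'etale $\varphi$-module $\bfD(T)$ over $\calA$. We put $\Omega(T)=\bfD(T(-1))\frac{dX}{X}$. Each $\gamma\in\Gamma$ has many lifts $\tilde\gamma$ to $\Omega(T)$. In general they neither commute with $\varphi$ nor define an action of $\Gamma$. The first result says that $\psi$ removes this ambiguity (cf.\ Theorem \ref{thm:psi}).

\begin{theorem*}
There is an exact sequence
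\[0\to\HIw^1(L,T)\xrightarrow{\Exp^*}\Omega(T)\xrightarrow{\psi-1}\Omega(T)\to\HIw^2(L,T)\to0,\]
and $\Exp^*(\gamma z)=\lim_{j\to\infty}\psi^j\tilde\gamma\Exp^*(z)$ for every lift $\tilde\gamma$ of $\gamma\in\Gamma$.
\end{theorem*}

Choose a system $\pi_m^\flat$ of $p$-power roots of $\pi_m$. Then $\ell_m=\log([\pi_m^\flat]/\pi_m)$ is a uniformizer of $\BdR^+$. Write $\Exp^*(z)=f\frac{dX}{X}$, and let $f_m\in\BdR^+\otimes V(-1)$ be the value of $f$ at $X=[\pi_m^\flat]$ (cf.\ Definition \ref{def:value}). The second result is the explicit reciprocity law (cf.\ Theorem \ref{thm:erl}). It needs neither overconvergence nor analyticity.

\begin{theorem*}
Let $V$ be de Rham and $x\in L_n\otimes_K\DdR(V')$. There are $r\geq1$ and $c_{m,i}\in L_m$ such that
\[[x,f_m]-\sum_{i=1}^rc_{m,i}\,\ell_m^{-i}\longrightarrow0\quad\text{in }\BdR/\BdR^+,\]
and for every such choice
\[\Tr_{L_n/\Qp}[x,\exp^*(z_n)]=\lim_{m\to\infty}\Tr_{L_m/\Qp}(c_{m,1}).\]
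\end{theorem*}

When $L/K$ is Galois, the same form $\Exp^*(z)$ gives the dual exponentials of the twists of $z$ by all de Rham representations of $\Gamma$ (cf.\ Remark \ref{rmk:twist}).

Now let $V$ be crystalline with Hodge--Tate weights $\geq1$. If $\mu_{p^\infty}\subset L$, every crystalline representation can be brought into this range by a Tate twist. Put $D=\Dcris(V(-1)|_{G_{L_0}})$. Let $\calH(D)$ be the space of series $F=\sum_{i\geq0}c_iX^i\in D[[X]]$ such that $c_{pi}=\varphi(c_i)$ and such that the elements $\varphi^{-j}(c_i)$ with $i\leq p^j$ are bounded. Put $F^{(m)}(Y)=\sum_i\varphi^{-j_m}(c_i)Y^i$. We call $F$ admissible if the jets of the $F^{(m)}$ at the $\pi_m$ respect the Hodge filtration in the limit (cf.\ Definition \ref{def:adm} and Proposition \ref{prop:jets}). The third result collects Theorems \ref{thm:cris}, \ref{thm:dual} and \ref{thm:log}.

\begin{theorem*}
\begin{enumerate}
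\item There is an isomorphism $z\mapsto F_z$ from $\HIw^1(L,T)[1/p]$ onto the space of admissible series in $\calH(D)$.
\item If $z_n=\exp(w)$ with $w\in L_n\otimes_WD$, then
\[w=\lim_{m\to\infty}\Tr_{L_m/L_n}\int_0^{\pi_m}\bigl(F_z^{(m)}(Y)-F_z^{(m)}(0)\bigr)\frac{dY}{Y}.\]
\item If $\zeta_{p^m}=Z_m(\pi_m)$ with $Z_m\in W[Y]$ for all $m$, then
\[\exp^*\bigl((z\otimes\varepsilon^{-1})_n\bigr)=\lim_{m\to\infty}\frac1{p^m}\Tr_{L_m/L_n}\left(\frac{\zeta_{p^m}F_z^{(m)}(\pi_m)}{\pi_mZ_m'(\pi_m)}\right).\]
\end{enumerate}
\end{theorem*}

The proofs have two ingredients. The first is a formula for the Bloch--Kato exponential as the Artin--Schreier--Witt coboundary of a principal part (Proposition \ref{prop:exp}). It does not involve $\Gamma$. The second is that $L$ is the limit of the Kummer towers $L_m(\pi_m^{1/p^\infty})$ (Lemma \ref{lem:sigma}), in which principal parts are rational functions.

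Several ideas come from earlier work. The exact sequence in the first theorem follows from the duality argument used in \cite{ScV16}; the new point there is the action of $\Gamma$. Computing cohomological pairings by residues, with Witt vectors of topologically nilpotent elements as error terms, goes back to Br\"uckner, Vostokov and Abrashkin (cf.\ \cite{Abr97,TR11}). The derivative $Z_m'(\pi_m)$ already occurs in Sen's formula for the Hilbert symbol \cite{Sen80}.

\begin{remark}
The theorems hold for every norm-compatible system $(\pi_m)$, and we do not construct one in closed form. We also do not construct a Mellin transform turning $F_z$ into a distribution on $\Gamma$.
\end{remark}

\section{Principal parts and the Bloch--Kato exponential}
We recall period rings and duality in Section \ref{subsec:rings}, and prove the formula for the exponential in Section \ref{subsec:pp}.

\subsection{Period rings and duality}\label{subsec:rings}
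Let $\Cb$ be the tilt of $\mathbb{C}_p$, with valuation $v$ such that $v(p^\flat)=1$, and let $\frakm$ be its maximal ideal. Let $e_m$ be the ramification index of $L_m/\Qp$. By \cite[\S\S2--4]{Win83}, the map $(\alpha_m)\mapsto(\lim_m\alpha_m^{q_m/p^i})_i$ identifies the field of norms of $L/K$ with a subfield $E=k((\varpi))$ of $\Cb$. Here $\varpi$ is the image of $(\pi_m)$, and $v(\varpi)=1/e_0$. The field $E^\sep$ is dense in $\Cb$, one has $H=\Gal(E^\sep/E)$, and $\widehat L$ is perfectoid with tilt the completed perfection of $E$.

Put $\At=W(\Cb)$ and $\At^+=W(\mathcal{O}_{\Cb})$. The element $\xi=p-[p^\flat]$ generates the kernel of $\theta$ on $\At^+$ and is a unit of $\At$. We embed $\calA$ in $\At$ by $X=[\varpi]$. Let $\calA^\ur\subset\At$ be the completed maximal unramified extension of $\calA$. Then $\bfD(T)=(\calA^\ur\otimes T)^H$ is an exact tensor functor (cf.\ \cite{Fon90}).

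For rational $s>0$, put $w_s(\sum p^n[a_n])=\min_n(n+s\,v(a_n))$ on $B^b=\At^+[1/p,1/X]$. For a compact interval $J$ with positive rational endpoints, let $B_J$ be the completion of $B^b$ for the $w_s$ with $s\in J$, and put $B_s=B_{[s,s]}$. Let $B^+$ be the completion of $\At^+[1/p]$ for all the $w_s$. We fix
\[s_0\in(1/p,1)\cap\mathbb{Q},\qquad s_1=ps_0,\qquad I=[s_0,s_1].\]
We use the following standard facts (cf.\ \cite[\S\S2--3]{Ber02} and \cite[Chapters 1, 2, 7, 8, 10]{FF18}).
\begin{itemize}
\item[(B1)] One has $w_s\circ\varphi=w_{ps}$, so $\varphi$ gives an isomorphism $B_{pJ}\to B_J$.
\item[(B2)] In $B_I$ the element $t$ is $\xi$ times a unit, and $B_I[1/t]/B_I=\BdR/\BdR^+$. In $B_{s_0}$ and $B_{s_1}$ it is a unit.
\item[(B3)] The sequence $0\to\Qp\to B_I\xrightarrow{\varphi-1}B_{s_0}\to0$ is exact. This is the cohomology of the structure sheaf of the Fargues--Fontaine curve.
\item[(B4)] One has $B_{\mathrm{cris}}^{\varphi=1}=B^+[1/t]^{\varphi=1}$. If $V'$ is crystalline with Hodge--Tate weights $\leq0$, then $\Dcris(V')\subset B^+\otimes V'$ and $B^+[1/t]\otimes\Dcris(V')=B^+[1/t]\otimes V'$.
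\item[(B5)] The ring $(B^b)^H$ is dense in $B_J^H$.
\end{itemize}
The space $t^{-r}\BdR^+/\BdR^+$ is a Banach space whose unit ball is the image of $\xi^{-r}\At^+$. Convergence in $\BdR/\BdR^+$ always means convergence in one of these spaces.

Since $H$ has $p$-cohomological dimension at most $1$, the module $\HH^1(L,T')$ is $p$-adically complete and $\HH^1(L,T')/p^N=\HH^1(L,T'/p^N)$. Local duality identifies $\HIw^i(L,T/p^N)$ with the Pontryagin dual of $\HH^{2-i}(L,T'/p^N)$. Hence
\begin{equation}\label{eq:dual}
\HIw^1(L,T)=\operatorname{Hom}_{\Zp}(\HH^1(L,T'),\Zp).
\end{equation}
We write $\langle y,z\rangle$ for this pairing. If $y$ comes from $L_n$, it is the Tate pairing of $y$ and $z_n$. We choose the sign so that $\langle y,\kappa(\alpha)\rangle=y(\rec\alpha)$ for $T=\Zp(1)$, where $\kappa$ is the Kummer map and $\rec$ sends uniformizers to arithmetic Frobenius elements. For $V$ de Rham, $\exp^*$ is defined by $\langle\exp x,z_n\rangle=\Tr_{L_n/\Qp}[x,\exp^*z_n]$.

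We put $\HIw^1(L,V)=\HIw^1(L,T)[1/p]$. If $H$ acts trivially on a representation $\rho$, then \eqref{eq:dual} gives $\HIw^1(L,T\otimes\rho)=\HIw^1(L,T)\otimes\rho$.

\subsection{Principal parts}\label{subsec:pp}
Let $W(\frakm)\subset\At^+$ be the ideal of Witt vectors with all components in $\frakm$. Put
\[\calQ^\circ=\At/W(\frakm),\qquad\calQ=\calQ^\circ[1/p].\]
Then $\calQ$ is a Banach space with unit ball $\calQ^\circ$, and $\calQ^\circ/p^N=W_N(\Cb)/W_N(\frakm)$ is a discrete $G_K$-module. The map $\varphi-1$ is surjective on $\At$ with kernel $\Zp$. It is bijective on $W(\frakm)$, where $\varphi^j\to0$ pointwise for the weak topology. We get an exact sequence
\[0\to\Zp\to\calQ^\circ\xrightarrow{\varphi-1}\calQ^\circ\to0.\]
For a closed subgroup $G\subset G_K$, let $\delta\colon(\calQ^\circ\otimes T')^G\to\HH^1(G,T')$ be the connecting map. We use the same letter modulo $p^N$, after inverting $p$, and on $(\At\otimes T')^G$. One has $\delta\circ\varphi=\delta$. On $\bfD(T')$ this is the usual Artin--Schreier--Witt map, so the sequence
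\begin{equation}\label{eq:asw}
0\to\HH^0(L,T'/p^N)\to\bfD(T')/p^N\xrightarrow{\varphi-1}\bfD(T')/p^N\xrightarrow{\ \delta\ }\HH^1(L,T'/p^N)\to0
\end{equation}
is exact.

\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item Every element of $(\calQ^\circ/p^N\otimes T')^H$ is the image of $\varphi^{-j}(a)$ for some $j\geq0$ and $a\in\bfD(T')$.
\item The map $\delta\colon(X^{-1}\At^+\otimes T')^H\to\HH^1(L,T')$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar E\subset\Cb$ be the algebraic closure of $E$, and view $\bar\frakm=\frakm\cap\bar E$ as a discrete $H$-module. We claim that $\HH^1(H,\bar\frakm\otimes T')=0$. A cocycle $c$ comes from the Galois group of a finite extension $E'$ of the perfection of $E$. If $\alpha\in E'$ has trace $1$, so has $\alpha^{1/p^j}$, and $v(\alpha^{1/p^j})\to0$. For $j$ large, $-\sum_g g(\alpha^{1/p^j})c_g$ therefore lies in $\bar\frakm\otimes T'$, and its coboundary is $c$. By induction, $\HH^1(H,W_N(\bar\frakm)\otimes T')=0$ for all $N$.

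(1) By density, $\calQ^\circ/p^N=W_N(\bar E)/W_N(\bar\frakm)$. So an invariant element lifts to $(W_N(\bar E)\otimes T')^H$. This group is $\bigcup_j\varphi^{-j}(\bfD(T')/p^N)$, because $W_N(\bar E)=\bigcup_j\varphi^{-j}(\calA^\ur/p^N)$.

(2) A class modulo $p$ equals $\delta(a)=\delta(\varphi^{-j}a)$ for some $a\in\bfD(T')/p$. For $j$ large, $\varpi\varphi^{-j}(a)$ lies in $(\bar\frakm\otimes T')^H$. By the claim it lifts successively to each $(W_N(\bar\frakm)\otimes T')^H$, hence to $(\At^+\otimes T')^H$. So the map is surjective modulo $p$, and both sides are $p$-adically complete.
\end{proof}

If $w_s(\sum p^i[a_i])\geq n$, then $a_i\in\frakm$ for all $i<n$, so the image of this element in $\calQ$ lies in $p^n\calQ^\circ$. The map $B^b\to\calQ$ thus extends to a continuous map
\[\pol_s\colon B_s\to\calQ,\]
which is $G_K$-equivariant and $\At^+[1/p]$-linear. By continuity, its kernel is a $B^+$-module and $\varphi\circ\pol_{ps}=\pol_s\circ\varphi$. Likewise, for $b\in B_J$ the element $\pol_s(b)$ does not depend on $s\in J$; we then write $\pol(b)$.

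\begin{definition}
By (B2), the map $\pol_{s_0}-\pol_{s_1}$ on $B_I[1/t]$ induces a $G_K$-equivariant map
\[\pp\colon\BdR/\BdR^+\to\calQ,\]
which we call the \textbf{principal part}.
\end{definition}

Let $\exp\colon(\BdR/\BdR^+\otimes V')^G\to\HH^1(G,V')$ be the connecting map of the sequence $0\to\Qp\to B_{\mathrm{cris}}^{\varphi=1}\to\BdR/\BdR^+\to0$. For $G=G_{L_n}$ it gives the Bloch--Kato exponential.

\begin{proposition}\label{prop:exp}
\begin{enumerate}
\item For $b\in\xi^{-r}W(\frakm)[1/p]$, the element $\pp(b)$ is the image of $b\in\At[1/p]$ in $\calQ$. In particular $\pp$ is continuous.
\item For every closed subgroup $G\subset G_K$, one has $\exp=\delta\circ\pp$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) In $B_{s_1}$ one has $\xi^{-1}=\sum_{i\geq0}[p^\flat]^ip^{-i-1}$. So $b$ is a limit there of elements of $W(\frakm)[1/p]$, and $\pol_{s_1}(b)=0$. In $B_{s_0}$ one has $\xi^{-1}=-\sum_{i\geq0}p^i[p^\flat]^{-i-1}$, and this series also converges $p$-adically in $\At$. This proves the formula. Since $X$ is a unit of $\BdR^+$, the image of $X\xi^{-r}\At^+$ is an open lattice in $t^{-r}\BdR^+/\BdR^+$, and $\pp$ maps it into $\calQ^\circ$.

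(2) The map $\pol_{s_1}\colon B_{\mathrm{cris}}^{\varphi=1}\to\calQ$ is the identity on $\Qp$. For $b\in B_{\mathrm{cris}}^{\varphi=1}$,
\[(\varphi-1)\pol_{s_1}(b)=\pol_{s_0}(\varphi b)-\pol_{s_1}(b)=\pp(b).\]
Thus $(\mathrm{id},\pol_{s_1},\pp)$ is a morphism from the exact sequence defining $\exp$ to the one defining $\delta$.
\end{proof}

\section{Application to Iwasawa cohomology}
We compute Iwasawa cohomology in Section \ref{subsec:psi}. In Section \ref{subsec:values} we explain how to evaluate a form at the uniformizers, and in Section \ref{subsec:erl} we prove the reciprocity law.

\subsection{The operator $\psi$ and the action of $\Gamma$}\label{subsec:psi}
Every element of $\bfD(T(-1))$ has a unique expression $\sum_{i=0}^{p-1}X^i\varphi(x_i)$. We put
\[\psi\Bigl(\sum_{i=0}^{p-1}X^i\varphi(x_i)\frac{dX}X\Bigr)=x_0\frac{dX}X,\qquad\Res\Bigl(\sum_{i\in\bbZ}a_iX^i\frac{dX}X\Bigr)=\Tr_{W/\Zp}(a_0).\]
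Then $\Res[\varphi a,\omega]=\Res[a,\psi\omega]$ for $a\in\bfD(T')$ and $\omega\in\Omega(T)$.

Let $\gamma\in\Gamma$ be induced by $g\in G_K$, and choose any series $S\in XW[[X]]$ lifting $g(\varpi)$. The automorphism $\sum a_iX^i\mapsto\sum g(a_i)S^i$ of $\calA$ extends uniquely to an automorphism $\tilde g$ of $\calA^\ur$ lifting $g|_{E^\sep}$. By uniqueness, $\tilde gh\tilde g^{-1}=ghg^{-1}$ for $h\in H$. Hence $\tilde\gamma=\tilde g\otimes g$ preserves $\bfD(T')$ and $\bfD(T(-1))$. We put $\tilde\gamma(f\frac{dX}X)=\tilde\gamma(f)\frac{dS}S$. Residues are invariant under a change of variable, so $\Res[\tilde\gamma a,\tilde\gamma\omega]=\Res[a,\omega]$.

\begin{theorem}\label{thm:psi}
\begin{enumerate}
\item There is an exact sequence
\[0\to\HIw^1(L,T)\xrightarrow{\Exp^*}\Omega(T)\xrightarrow{\psi-1}\Omega(T)\to\HIw^2(L,T)\to0,\]
in which $\Exp^*$ is characterized by $\Res[a,\Exp^*z]=\langle\delta a,z\rangle$ for all $a\in\bfD(T')$.
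\item Say that $\omega\in\Omega(T)$ \textbf{represents} $z$ if $\psi^j\omega\to\Exp^*(z)$ $p$-adically. If $\omega$ represents $z$, then $\tilde\gamma\omega$ represents $\gamma z$.
\item Let $\alpha\in\varprojlim L_m^\times=E^\times$, and let $U\in W((X))^\times$ be any lift of $\alpha$. Then $dU/U$ represents $\kappa(\alpha)\in\HIw^1(L,\Zp(1))$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The module $\bfD(T')/p^N$ is finite free over the locally compact ring $W_N(k)((X))$, and the residue pairing identifies its Pontryagin dual with $\Omega(T)/p^N$. Let $M$ be the $W_N(k)[[X]]$-span of a basis. For $n$ large, $\varphi$ preserves $X^nM$ and is topologically nilpotent on it. So $\varphi-1$ is an open map, and the Pontryagin dual of \eqref{eq:asw} is exact. This dual is the required sequence for $T/p^N$. The groups $\HIw^1(L,T/p^N)$ are compact and the images of $\psi-1$ form a surjective system, so the limit over $N$ is exact.

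(2) The residue pairing is perfect modulo $p^N$. Therefore $\omega$ represents $z$ if and only if, for every $N$ and all large $j$,
\begin{equation}\label{eq:rep}
\Res[\varphi^ja,\omega]\equiv\langle\delta a,z\rangle\pmod{p^N}\quad\text{for all }a\in\bfD(T').
\end{equation}
By Dwork's lemma, for $x\in\calA^\ur$ there are $x_i\in\calA^\ur$ with
\begin{equation}\label{eq:ghost}
\varphi^j(x)=\sum_{i=0}^jp^ix_i^{p^{j-i}}.
\end{equation}
The ring homomorphisms $\tilde g^{-1},g^{-1}\colon\calA^\ur\to\At$ are congruent modulo $p$. By \eqref{eq:ghost} they are congruent modulo $p^{j+1}$ on $\varphi^j(\calA^\ur)$. Given $a\in\bfD(T')$, put $a'=\tilde\gamma^{-1}\varphi^Na\in\bfD(T')$. For $j\geq N$ we get, modulo $p^N$,
\[\tilde\gamma^{-1}\varphi^ja\equiv g^{-1}\varphi^ja\equiv\varphi^{j-N}a',\qquad\delta a'\equiv\gamma^{-1}\delta a.\]
For $j$ large, independently of $a$, it follows that
\[\Res[\varphi^ja,\tilde\gamma\omega]\equiv\Res[\varphi^{j-N}a',\omega]\equiv\langle\gamma^{-1}\delta a,z\rangle=\langle\delta a,\gamma z\rangle\pmod{p^N}.\]

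(3) Local class field theory is compatible with the field of norms \cite[Th\'eor\`eme 3.2.2]{Lau88}. Thus $\langle\delta x,\kappa(\alpha)\rangle=(\delta x)(\rec_E\alpha)$ for $x\in\calA$. Take the $x_i$ of \eqref{eq:ghost} in $\calA$. The image of $x$ in $W_{j+1}(\Cb)$ is the Witt vector $(\bar x_0,\dots,\bar x_j)$. The Schmid--Witt formula (cf.\ \cite{Wit37,ScV16}) states that the character attached to this vector takes the value $\Res\bigl(\sum_ip^ix_i^{p^{j-i}}\,dU/U\bigr)\bmod p^{j+1}$ at $\rec_E\alpha$. This is \eqref{eq:rep}.
\end{proof}

\subsection{Values at the uniformizers}\label{subsec:values}
Put $Y_m=[\pi_m^\flat]$, and let $P_m\in W[Y]$ be the minimal polynomial of $\pi_m$. It is Eisenstein of degree $e_m$, and $P_m(Y_m)$ generates $\xi\At^+$. Thus $Y_m-\pi_m$ and $\ell_m=\log(Y_m/\pi_m)$ are uniformizers of $\BdR^+$.

\begin{lemma}\label{lem:sigma}
There are isometric $k$-embeddings $\sigma_m\colon\Cb\to\Cb$ such that $\sigma_m(\varpi)=(\pi_m^\flat)^{q_m}$ and $\sigma_m(a)\to a$ for every $a\in\Cb$.
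\end{lemma}
\begin{proof}
For $i\leq j_m$, the $i$-th component of $(\pi_m^\flat)^{q_m}$ is $\pi_m^{q_m/p^i}$. So these elements tend to $\varpi$, and they have the same valuation as $\varpi$. This defines $\sigma_m$ on $E$ with the required properties.

By Krasner's lemma, $E^\sep$ is an increasing union of fields $E(\alpha_i)$ with $i\geq0$. By continuity of roots, for fixed $i$ the $\sigma_m$ have extensions to $E(\alpha_i)$ that tend pointwise to the inclusion. Hence there are integers $i(m)\to\infty$ and extensions to $E(\alpha_{i(m)})$ such that, for $m$ large, $v(\sigma_m\alpha_l-\alpha_l)\geq i(m)$ for all $l\leq i(m)$. Extend these arbitrarily to $E^\sep$. They are isometric and converge pointwise to the inclusion, and so do their continuous extensions to $\Cb$.
\end{proof}

The maps $\sigma_m$ act on $\At$ and tend pointwise to the identity for the weak topology. They also induce isometric embeddings of $\calQ$ into itself. These tend pointwise to the identity, because $W_N(\frakm)$ is open in $W_N(\Cb)$. Put $\iota_m=\varphi^{-j_m}\circ\sigma_m$. On $\calA$ it is the substitution
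\[\iota_m\Bigl(\sum a_iX^i\Bigr)=\sum\varphi^{-j_m}(a_i)Y_m^i.\]
Let $f\in\bfD(T(-1))$. Modulo $p^N$, its coordinates lie in $X^{-c}\At^+$ for some $c$. So those of $\iota_m(f)$ lie in $X^{-1}\At^+$ modulo $p^N$ once $q_m\geq c$. This justifies the following definition.

\begin{definition}\label{def:value}
A \textbf{sequence of values} of $f$ is a sequence $f_m\in X^{-1}\At^+\otimes T(-1)\subset\BdR^+\otimes V(-1)$ such that $f_m-\iota_m(f)\to0$ $p$-adically in $\At\otimes T(-1)$.
\end{definition}

A Laurent series $R\in L_m((Y-\pi_m))$ has a value $R(Y_m)\in\BdR$. We put
\[\res_m(R)=\Tr_{L_m/\Qp}\res_{Y=\pi_m}\Bigl(R\,\frac{dY}Y\Bigr).\]
This is the trace of the coefficient of $\ell_m^{-1}$ in $R(Y_m)\in L_m((\ell_m))$. Fix $r\geq1$ and put $\calR_m=YP_m^{-r}W[[Y]]$. An element of $\calR_m$ has a Laurent expansion on the annulus $|\pi_m|<|Y|<1$. This is also its expansion in $\calA$, written in the variable $Y$.

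\begin{lemma}\label{lem:kummer}
\begin{enumerate}
\item Every polar part of order $\leq r$ at $\pi_m$ with coefficients in $L_m$ comes from an element of $\calR_m[1/p]$.
\item Let $R=\sum_{i\in\bbZ}b_iY^{-i}\in\calR_m$. Then $v_p(b_i)\geq i/e_m-r$. If $\Phi=\sum_{i\geq0}c_iY^i\in W[1/p][[Y]]$ converges on the open unit disc, then $\res_m(R\Phi)=\Tr_{W/\Zp}\sum_{i\geq0}b_ic_i$.
\item If $U\in\calA$ and $U(Y_m)\in\At^++p^N\At$, then $U\in W[[Y]]+p^N\calA$.
\item If $R\in\calR_m[1/p]$ and $R(Y_m)\in p^{N+r}\xi^{-r}\At^++\BdR^+$ with $N\in\bbZ$, then $R$ has the same polar part at $\pi_m$ as an element of $p^N\calR_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $W[1/p][Y]/P_m^r\to L_m[Y]/(Y-\pi_m)^r$ is injective, hence bijective by comparing dimensions, and $Y$ is a unit there.

(2) The bound holds because $P_m\in Y^{e_m}(1+pY^{-e_m}W[Y])$. The formula is the residue theorem for $R\Phi\,dY/Y$, whose poles in the open unit disc are among the roots of $P_m$.

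(3) A Laurent series over $k$ that is integral at $\pi_m^\flat$ is a power series. Subtract a lift of it, divide by $p$, and use induction on $N$.

(4) We may assume $R=YU/P_m^r$ with $U$ a polynomial of degree $<re_m$. Since $Y_m$ divides $p$ in $\At^+/\xi$, it divides $p^r$ in $\At^+/\xi^r$. Hence $U(Y_m)\in p^N\At^++\xi^r\BdR^+$. Suppose $U\notin p^NW[Y]$. A primitive multiple $U_0\in W[Y]$ of $U$ then satisfies $U_0(Y_m)\in p\At^++\xi^r\At^+$. This is impossible, since a nonzero polynomial over $k$ of degree $<re_m$ has valuation $<r$ at $\pi_m^\flat$.
\end{proof}

\subsection{The explicit reciprocity law}\label{subsec:erl}
\begin{theorem}\label{thm:erl}
Let $V$ be any $p$-adic representation. Let $f\frac{dX}X$ represent $z\in\HIw^1(L,T)$, let $(f_m)$ be a sequence of values of $f$, and let $x\in(\BdR/\BdR^+\otimes V')^H$. There are $R_m\in L_m((Y-\pi_m))$ such that
\[[x,f_m]-R_m(Y_m)\longrightarrow0\quad\text{in }\BdR/\BdR^+,\]
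and for every such sequence
\[\langle\exp x,z\rangle=\lim_{m\to\infty}\res_m(R_m).\]
If $V$ is de Rham and $x$ comes from $L_n\otimes_K\DdR(V')$, the left side is $\Tr_{L_n/\Qp}[x,\exp^*(z_n)]$.
\end{theorem}
\begin{proof}
By parts (1), (2) and (4) of Lemma \ref{lem:kummer}, if $R_m(Y_m)\to0$ then $\res_m(R_m)\to0$. So it suffices to construct one sequence with both properties.

After multiplying $x$ by a power of $p$, we may assume that it is the class of some $\hat x\in X^3\xi^{-r}\At^+\otimes T'$. By Proposition \ref{prop:exp}(1), the image of $X^{-2}\hat x$ in $\calQ^\circ\otimes T'$ is $\pp(X^{-2}x)$, which is $H$-invariant. Fix $N$. Apply Lemma \ref{lem:approx}(1) to this element and multiply the result by $X^2$. We obtain $j\geq0$ and $a\in\bfD(T')$ with
\begin{equation}\label{eq:a}
\varphi^{-j}(a)\equiv\hat x\mod(p^N\At+X^2\At^+)\otimes T'.
\end{equation}
By Proposition \ref{prop:exp}, $\langle\delta a,z\rangle\equiv\langle\exp x,z\rangle\pmod{p^N}$.

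Let $m$ be large, and put $a_m=\varphi^{j_m-j}(a)\in\bfD(T')$. The subgroup in \eqref{eq:a} is open for the weak topology. So $\iota_m(a_m)=\sigma_m(\varphi^{-j}a)$ is also congruent to $\hat x$ modulo this subgroup. Moreover $\iota_m(f)\equiv f_m\pmod{p^N}$. Let $U_m$ be the series obtained from $[a_m,f]\in\calA$ by applying $\varphi^{-j_m}$ to its coefficients. Then
\begin{equation}\label{eq:U}
U_m(Y_m)=[\iota_ma_m,\iota_mf]\equiv[\hat x,f_m]\mod p^N\At+X\At^+.
\end{equation}
We have $[\hat x,f_m]\in X^2\xi^{-r}\At^+$ and $X\in Y_m\At^+$. Thus Lemma \ref{lem:kummer}(3) applies to $Y^{-1}P_m^rU_m$, and shows that $U_m\equiv R_m\pmod{p^N}$ for some $R_m\in\calR_m$. By \eqref{eq:U},
\[R_m(Y_m)-[\hat x,f_m]\in\xi^{-r}\At^+\cap(p^N\At+\At^+)=p^N\xi^{-r}\At^++\At^+.\]
On the other hand, Lemma \ref{lem:kummer}(2) with $\Phi=1$ and \eqref{eq:rep} give, for $m$ large,
\[\res_m(R_m)\equiv\Res\Bigl[\varphi^{j_m-j}a,f\frac{dX}X\Bigr]\equiv\langle\delta a,z\rangle\equiv\langle\exp x,z\rangle\pmod{p^N}.\]
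Letting $N$ tend to infinity slowly enough with $m$ gives the required sequence.
\end{proof}

\begin{remark}\label{rmk:twist}
Suppose $H$ acts trivially on $\rho$. If $\omega$ represents $z$ and $w\in\rho$, then $\omega\otimes w$ represents $z\otimes w\in\HIw^1(L,T\otimes\rho)$. So the values of one form give the dual exponentials of all de Rham twists of $z$.
\end{remark}

\section{Crystalline representations}
\noindent\textbf{Convention.} In this section $V$ is crystalline with Hodge--Tate weights $\geq1$. We put $D=\Dcris(V(-1)|_{G_{L_0}})$ and $D'=\Dcris(V'|_{G_{L_0}})$. These are dual $\varphi$-modules over $W[1/p]$, and $\Tr$ denotes the trace from $W[1/p]$ to $\Qp$.
\medskip

We describe $\HIw^1(L,V)$ by power series in Section \ref{subsec:series}, and prove the two interpolation formulas in Sections \ref{subsec:dual} and \ref{subsec:log}. Note that $D'\subset B^+\otimes V'$ by (B4). By weak admissibility the slopes of $D'$ are nonnegative, so the operators $\varphi^j$ on $D'$ and $\varphi^{-j}$ on $D$ are bounded uniformly in $j\geq0$.

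\subsection{Admissible series}\label{subsec:series}
The ring $(\At^+)^H$ is the $(p,X)$-adic completion of $W[X^{1/p^\infty}]$. By (B5), $B_s^H$ therefore consists of the series
\[b=\sum_{\nu\in\bbZ[1/p]}a_\nu X^{-\nu},\qquad a_\nu\in W[1/p],\qquad v_p(a_\nu)-s\nu/e_0\to\infty,\]
and $w_s(b)=\min_\nu(v_p(a_\nu)-s\nu/e_0)$. We have $\pol_s(b)=\sum_{\nu\geq0}a_\nu X^{-\nu}$. The $X^{-\nu}$ with $\nu\geq0$ are orthonormal in $\calQ$, because the $\varpi^{-\nu}$ are linearly independent in $\Cb/\frakm$.

Let $F=\sum c_iX^i\in\calH(D)$. For $\nu\geq0$ in $\bbZ[1/p]$, put $c_\nu=\varphi^{-j}(c_{p^j\nu})$ with $j$ large. By definition of $\calH(D)$, the $c_\nu$ with $\nu\leq1$ are bounded. Since $c_{p\nu}=\varphi(c_\nu)$, the norm of $c_\nu$ grows at most polynomially in $\nu$. Hence $F^{(m)}=\sum_ic_{i/q_m}Y^i$ converges on the open unit disc, and there are continuous linear forms
\[\lambda_{F,s}\colon B_s^H\otimes_WD'\to\Qp,\qquad\Bigl(\sum a_\nu X^{-\nu}\Bigr)\otimes d\mapsto\Tr\sum_{\nu\geq0}a_\nu[d,c_\nu].\]
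They satisfy $\lambda_{F,s_0}\circ\varphi=\lambda_{F,s_1}$, and $\lambda_{F,s_0}=\lambda_{F,s_1}$ on $B_I^H\otimes D'$.

Since $\widehat L=\mathbb{C}_p^H$ is perfectoid, $\theta$ maps $(\At^+)^H[1/p]$ onto $\mathbb{C}_p^H$, and $\xi\At^+$ has an $H$-invariant generator. So $B_I[1/t]^H\to(\BdR/\BdR^+)^H$ is surjective, and $\lambda_{F,s_0}-\lambda_{F,s_1}$ induces a linear form $\lambda_F$ on $(\BdR/\BdR^+)^H\otimes_WD'$. Explicitly,
\begin{equation}\label{eq:lambda}
\lambda_F(b\otimes d)=\Tr\sum_{\nu\geq0}a_\nu[d,c_\nu]\qquad\text{if }\pp(b)=\sum_{\nu\geq0}a_\nu X^{-\nu}.
\end{equation}
We also view $\lambda_F$ as a linear form on $\BdR^H\otimes_WD'=(\BdR\otimes V')^H$.

\begin{definition}\label{def:adm}
The series $F$ is \textbf{admissible} if $\lambda_F$ vanishes on $\Fil^0(\BdR^H\otimes_WD')=(\BdR^+\otimes V')^H$.
\end{definition}

The next proposition shows that this is a condition on the jets of the $F^{(m)}$ at the $\pi_m$.

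\begin{proposition}\label{prop:jets}
Let $b\in(\BdR/\BdR^+)^H$ and $d\in D'$. There are $R_m\in L_m((Y-\pi_m))$ with $R_m(Y_m)\to b$, and for every such sequence
\[\lambda_F(b\otimes d)=\lim_{m\to\infty}\res_m\bigl(R_m\cdot[d,F^{(m)}]\bigr).\]
\end{proposition}
\begin{proof}
Existence is Theorem \ref{thm:erl} for $T=\Zp(1)$ and the form $\frac{dX}X$. Since $R_m(Y_m)$ is bounded, Lemma \ref{lem:kummer} lets us assume that $R_m=\sum_ib_{m,i}Y^{-i}$ lies in $p^{-c}\calR_m$, with $c$ and $r$ independent of $m$. Put $a_{m,\nu}=b_{m,\nu q_m}$ if $\nu q_m\in\bbZ$, and $a_{m,\nu}=0$ otherwise. The same lemma gives
\[\res_m\bigl(R_m[d,F^{(m)}]\bigr)=\Tr\sum_{\nu\geq0}a_{m,\nu}[d,c_\nu],\qquad v_p(a_{m,\nu})\geq\nu/e_0-r-c.\]
By Proposition \ref{prop:exp}(1),
\[\sigma_m\Bigl(\sum_{\nu\geq0}a_{m,\nu}X^{-\nu}\Bigr)=\pp(R_m(Y_m))\longrightarrow\pp(b).\]
The $\sigma_m$ are isometric on $\calQ$ and $\sigma_m(\pp b)\to\pp(b)$. Therefore $\sum_{\nu\geq0} a_{m,\nu}X^{-\nu}\to\pp(b)$. In the notation of \eqref{eq:lambda}, this means $a_{m,\nu}\to a_\nu$ uniformly in $\nu$. The $a_{m,\nu}$ decay exponentially in $\nu$, uniformly in $m$, while $c_\nu$ grows polynomially. So we may pass to the limit in the sum.
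\end{proof}

\begin{theorem}\label{thm:cris}
For $z\in\HIw^1(L,V)$, define $F_z=\sum_{i\geq0}c_iX^i$ by
\[\Tr[d,c_i]=\langle\delta\pol(X^{-i}d),z\rangle\quad\text{for all }d\in D'.\]
Then $z\mapsto F_z$ is an isomorphism from $\HIw^1(L,V)$ onto the space of admissible series in $\calH(D)$. Moreover,
\begin{equation}\label{eq:rec}
\langle\exp x,z\rangle=\lambda_{F_z}(x)\quad\text{for all }x\in\BdR^H\otimes_WD'.
\end{equation}
\end{theorem}
\begin{proof}
The linear form $\lambda_z=\langle\delta(\cdot),z\rangle$ on $(\calQ\otimes V')^H$ is continuous and $\varphi$-invariant. Define $c_\nu$ for all $\nu\in\bbZ[1/p]$ by $\Tr[d,c_\nu]=\lambda_z(\pol(X^{-\nu}d))$. Invariance gives $c_{p\nu}=\varphi(c_\nu)$. Continuity gives $v_p(c_\nu)\geq-s_0\nu/e_0-C$, where $v_p$ refers to a fixed lattice in $D$ and $C$ is a constant. For $\nu<0$ this forces $c_\nu=\lim_j\varphi^{-j}(c_{p^j\nu})=0$. Hence $F_z\in\calH(D)$, and by continuity
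\begin{equation}\label{eq:circle}
\lambda_{F_z,s}=\lambda_z\circ\pol_s\quad\text{on }B_s^H\otimes_WD'.
\end{equation}
For $x\in B_I[1/t]^H\otimes D'$ we get $\lambda_{F_z}(x)=\lambda_z(\pp x)$, which is $\langle\exp x,z\rangle$ by Proposition \ref{prop:exp}. Both sides of \eqref{eq:rec} vanish on $(\BdR^+)^H\otimes D'$, so \eqref{eq:rec} holds for all $x$. In particular $F_z$ is admissible.

By (B2) and (B4), $B_{s_0}^H\otimes_WD'=(B_{s_0}\otimes V')^H$ as Banach spaces. We claim that
\begin{equation}\label{eq:pres}
(B_I\otimes V')^H\xrightarrow{\varphi-1}(B_{s_0}\otimes V')^H\xrightarrow{\delta\circ\pol_{s_0}}\HH^1(L,V')\to0
\end{equation}
is exact. The composite is zero, and the second map is surjective by Lemma \ref{lem:approx}(2). Let $a$ lie in the middle term. By (B3), write $a=(\varphi-1)b$ with $b\in B_I\otimes V'$. Then $\delta\pol_{s_0}(a)$ is the class of the cocycle $h\mapsto(h-1)b\in V'$. If this class is zero, we can change $b$ by an element of $V'$ to make it invariant. This proves the claim.

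By \eqref{eq:circle} and \eqref{eq:pres}, the series $F_z$ determines $z$. Conversely, let $F$ be admissible. An element $b$ of $(B_I\otimes V')^H\subset B_I[1/t]^H\otimes D'$ lies in $\Fil^0$, so
\[\lambda_{F,s_0}(b)=\lambda_{F,s_1}(b)=\lambda_{F,s_0}(\varphi b).\]
By \eqref{eq:pres}, $\lambda_{F,s_0}$ factors through $\HH^1(L,V')$. It is bounded on $(X^{-1}\At^+\otimes T')^H$, hence on $\HH^1(L,T')$ by Lemma \ref{lem:approx}(2). By \eqref{eq:dual} it comes from a class $z\in\HIw^1(L,V)$, and $F_z=F$.
\end{proof}

\begin{remark}
For $V=\Qp(1)$ one has $\Exp^*(z)=F_z\frac{dX}X$. In general, \eqref{eq:circle} gives $\lambda_{F_{\gamma z},s}=\lambda_{F_z,s}\circ\gamma^{-1}$. So the action of $\Gamma$ on admissible series is computed by expanding the powers of $[\gamma^{-1}\varpi]$ in powers of $X$.
\end{remark}

\subsection{Interpolation of dual exponentials}\label{subsec:dual}
Assume here that $\mu_{p^\infty}\subset L$. After omitting some layers, we have $\zeta_{p^m}\in L_m$. Choose $Z_m\in W[Y]$ with $Z_m(\pi_m)=\zeta_{p^m}$, and put
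\[t_m=p^m\log(Z_m(Y)/\zeta_{p^m})\in L_m[[Y-\pi_m]].\]
Since $Z_m(Y_m)/[\varepsilon^{1/p^m}]\in1+\xi\At^+$, we have
\begin{equation}\label{eq:tm}
t_m(Y_m)=t+p^m\log\bigl(Z_m(Y_m)/[\varepsilon^{1/p^m}]\bigr)\longrightarrow t\quad\text{in every }\BdR^+/t^r.
\end{equation}
In particular, $Z_m'(\pi_m)\neq0$ for $m$ large.

\begin{theorem}\label{thm:dual}
Let $V_0=V(-1)$, a crystalline representation with Hodge--Tate weights $\geq0$.
\begin{enumerate}
\item For $F\in\calH(D)$ and $n\geq0$, the following limit exists in $L_n\otimes_WD$:
\[\ev_n(F)=\lim_{m\to\infty}\frac1{p^m}\Tr_{L_m/L_n}\left(\frac{\zeta_{p^m}F^{(m)}(\pi_m)}{\pi_mZ_m'(\pi_m)}\right).\]
\item For $z\in\HIw^1(L,V_0)$, one has $\exp^*(z_n)=\ev_n(F_{z\otimes\varepsilon})$.
\item If the weights of $V_0$ lie in $\{0,1\}$, then $F$ is admissible if and only if $\ev_n(F)\in\Fil^0(L_n\otimes_WD)$ for all $n$.
\end{enumerate}
\end{theorem}
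\begin{proof}
Let $x_0\in L_n$ and $d\in D'$. By \eqref{eq:tm}, Proposition \ref{prop:jets} applies to $b=x_0/t$ and $R_m=x_0/t_m$. Since $t_m'(\pi_m)=p^mZ_m'(\pi_m)/\zeta_{p^m}$ and $x_0,d$ are arbitrary, the limit $\ev_n(F)$ exists and
\[\lambda_F(x_0t^{-1}\otimes d)=\Tr_{L_n/\Qp}\bigl(x_0[d,\ev_n(F)]\bigr).\]
The elements $x_0t^{-1}d\otimes\varepsilon$ span $\DdR(V_0'|_{G_{L_n}})$, so (2) follows from \eqref{eq:rec}.

In case (3), the image of $\Fil^0$ in $(\BdR/\BdR^+)^H\otimes D'$ is $t^{-1}\widehat L\otimes_{L_0}\Fil^1(L_0\otimes D')$. The form $\lambda_F$ is continuous on $t^{-1}\widehat L\otimes D'$, because a lattice of $t^{-1}\widehat L$ lifts to a bounded subset of $t^{-1}B_I^H$. Finally, $L$ is dense in $\widehat L$, and $\Fil^0(L_n\otimes D)$ is the orthogonal of $\Fil^1(L_n\otimes D')$.
\end{proof}

\subsection{Interpolation of logarithms}\label{subsec:log}
We no longer assume $\mu_{p^\infty}\subset L$. We use the following theorem of Kato \cite[Chapter II, Theorem 1.4.1]{Kat93}. Suppose the image of $y\in\HH^1(L_n,V')$ in $\HH^1(L_n,\BdR\otimes V')$ is the class of $g\mapsto\log\chi(g)\cdot x$, with $x\in L_n\otimes_WD'$. Then
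\begin{equation}\label{eq:kato}
\langle y,\exp w\rangle=-\Tr_{L_n/\Qp}[x,w]\qquad\text{for all }w\in L_n\otimes_WD.
\end{equation}
The sign for our conventions is read off from $V=\Qp(1)$, where $\chi(\rec\alpha)=N_{L_n/\Qp}(\alpha)^{-1}$ for a unit $\alpha$.

\begin{theorem}\label{thm:log}
Let $z\in\HIw^1(L,V)$ and $F_z=\sum c_iX^i$. If $z_n=\exp(w)$ with $w\in L_n\otimes_WD$, then
\[w=\lim_{m\to\infty}\Tr_{L_m/L_n}\Bigl(\sum_{i\geq1}\frac{\pi_m^i}{i}\otimes\varphi^{-j_m}(c_i)\Bigr).\]
\end{theorem}
\begin{proof}
Fix $x_0\in L_n$ and $d\in D'$. We construct a class $y$ to which \eqref{eq:kato} applies with $x=x_0\otimes d$, and compute $\langle y,z\rangle$ from $F_z$. Let $\tau_m$ be the trace from $L_m$ to $W[1/p]$. For $m\geq n$, put
\[\alpha_m=\tau_m\bigl(x_0\log(1-\pi_m/Y_m)\bigr)=\sum_{i\geq1}b_{m,i}Y_m^{-i}\in B_{s_0},\qquad b_{m,i}=-\tau_m(x_0\pi_m^i)/i,\]
where the logarithm is taken in $L_m\otimes_WB_{s_0}$.

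\smallskip\noindent\textbf{Step 1: the class $y$.} Let $P$ be the minimal polynomial of $\pi_m$ over $L_n$. It is Eisenstein of degree $q=q_m/q_n$ with $P(0)=\pm\pi_n$, and
\begin{equation}\label{eq:logP}
\sum_{i\geq1}b_{m,i}Y^{-i}=\tau_n\bigl(x_0\log(P(Y)/Y^q)\bigr).
\end{equation}
Both $P(Y_m)$ and $Y_n-\pi_n$ generate the kernel of $\theta$ on $\mathcal{O}_{L_n}\otimes_W\At^+$, and $Y_n/Y_m^q$ is the Teichm\"uller lift of a unit. Hence
\[\eta=\frac{P(Y_m)/Y_m^q}{1-\pi_n/Y_n}\]
is a unit of $\mathcal{O}_{L_n}\otimes_W\At^+$. It is congruent to $1$ modulo $\pi_n$, and to a root of unity modulo $W(\frakm)$. So $\log\eta\in L_n\otimes_WW(\frakm)$, and
\[\alpha_m-\alpha_n\in W(\frakm)[1/p].\]
This argument allows any choice of $\pi_m^\flat$. Taking $m=n$ and the choice $g(\pi_n^\flat)$ gives $(g-1)\alpha_n\in W(\frakm)[1/p]$ for $g\in G_{L_n}$.

The kernel of $\pol_{s_0}$ is a $B^+$-module, so $\pol_{s_0}(bd)$ depends only on $\pol_{s_0}(b)$ for $b\in B_{s_0}$. Therefore $\pol_{s_0}(\alpha_nd)$ is $G_{L_n}$-invariant. We put $y=\delta\pol_{s_0}(\alpha_nd)\in\HH^1(L_n,V')$.

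\smallskip\noindent\textbf{Step 2: the pairing with $z$.} Fix $s\in(s_0,1)$. The element $P(Y)/Y^q-1$ is $\pi_n$ times an integral polynomial of degree $\leq q$ in $Y^{-1}$. By \eqref{eq:logP},
\[v_p(b_{m,i})\geq\min_{l\geq i/q}\bigl(l/e_n-v_p(l)\bigr)-C\geq s\,i/e_m-C',\]
with $C$ and $C'$ independent of $m$. Put $\beta_m=\sum_ib_{m,i}X^{-i/q_m}\in B_{s_0}^H$. Then $\sigma_m(\pol_{s_0}\beta_m)=\pol_{s_0}(\alpha_m)=\pol_{s_0}(\alpha_n)$. As in the proof of Proposition \ref{prop:jets}, it follows that $\pol_{s_0}(\beta_m)\to\pol_{s_0}(\alpha_n)$, so the coefficients of the $\beta_m$ converge uniformly. By the bound above, $\beta_m$ converges in $B_{s_0}^H$ to an element $\beta$ with $\pol_{s_0}(\beta)=\pol_{s_0}(\alpha_n)$. Now \eqref{eq:circle} gives
\begin{equation}\label{eq:pair}
\langle y,z\rangle=\lambda_{F_z,s_0}(\beta d)=\lim_m\lambda_{F_z,s_0}(\beta_md)=-\lim_m\Tr_{L_m/\Qp}\Bigl(x_0\sum_{i\geq1}\frac{\pi_m^i}i[d,c_{i/q_m}]\Bigr).
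\end{equation}

\smallskip\noindent\textbf{Step 3: the image of $y$ over $\BdR$.} By (B3), choose $b\in B_I\otimes V'$ with $(\varphi-1)b=\alpha_nd$. For $g\in G_{L_n}$, put $A_g=(g-1)(\alpha_nd)\in W(\frakm)\otimes_WD'$. The series $\sum_{j\geq0}\varphi^j(A_g)$ converges in $B_I\otimes V'$, and $\pol$ kills its sum. The element
\[y_g=(g-1)b+\sum_{j\geq0}\varphi^j(A_g)\]
is killed by $\varphi-1$, so it lies in $V'$. Applying $\pol$ shows that $g\mapsto y_g$ represents $y$.

We show first that the terms with $j\geq1$ form a coboundary in $\BdR^+\otimes V'$. Write $gY_n=[\varepsilon]^{c(g)}Y_n$, so that $(g-1)\ell_n=c(g)t$. Put $\alpha^+=\tau_n(x_0\log(1-Y_n/\pi_n))$. It lies in $B_J$ for every $J\subset(1,\infty)$, and $w_s(\alpha^+)\to\infty$ as $s\to\infty$. The identity
\[\frac{1-\pi_n/gY_n}{1-\pi_n/Y_n}=[\varepsilon]^{-c(g)}\,\frac{1-gY_n/\pi_n}{1-Y_n/\pi_n}\]
gives $A_g=(g-1)(\alpha^+d)-c(g)\,t\,\tau_n(x_0)d$ in $B_J\otimes V'$. Since $p^jI\subset(1,\infty)$ for $j\geq1$, we obtain
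\[\sum_{j\geq1}\varphi^j(A_g)=(g-1)\Bigl(\sum_{j\geq1}\varphi^j(\alpha^+d)-\ell_n\sum_{j\geq1}p^j\varphi^j(\tau_n(x_0)d)\Bigr).\]
The two sums on the right converge in $B_I\otimes V'$ and in $D'$ respectively.

It remains to treat $A_g$. The logarithm extends to a Galois-equivariant homomorphism $(\BdR^+)^\times\to\BdR^+$ with $\log p=0$. The ring $L_n\otimes_W\BdR^+$ is a product of copies of $\BdR^+$, indexed by the $W$-embeddings of $L_n$. The factor given by the inclusion is stable under $G_{L_n}$. In that factor $1-\pi_n/Y_n$ is $t$ times a unit, and in the other factors it is a unit. Let $\eta'$ be the unit of $L_n\otimes_W\BdR^+$ with these components. Then
\[A_g=\log\chi(g)\cdot x_0d+(g-1)\bigl(\tau_n(x_0\log\eta')\,d\bigr).\]
So \eqref{eq:kato} applies to $y$ with $x=x_0\otimes d$. Comparing it with \eqref{eq:pair} for all $x_0$ and $d$ proves the theorem.
\end{proof}

\section{The false Tate curve extension of $\Qp$}
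Let $p\geq3$ and $L=\Qp(\mu_{p^\infty},p^{1/p^\infty})$. We take $L_0=\Qp(\zeta_p)$ and $L_m=\Qp(\zeta_{p^m},p^{1/p^m})$ for $m\geq1$. Then $W=\Zp$ and $j_m=2m-1$. Choose $Z_m,M_m\in\Zp[Y]$ with $Z_m(\pi_m)=\zeta_{p^m}$ and $M_m(\pi_m)=p^{1/p^m}$. With $p^\flat=(p^{1/p^m})_m$, put
\[u=\log([p^\flat]/p),\qquad t_m=p^m\log\frac{Z_m(Y)}{\zeta_{p^m}},\qquad u_m=p^m\log\frac{M_m(Y)}{p^{1/p^m}}.\]
The space $\Qp t\oplus\Qp u$ is the $p$-adic representation attached to the Tate curve $\mathbb{G}_m/p^{\bbZ}$. Let $\rho$ be a tensor product of a symmetric power of this space, a power of $\chi$, and a representation of $\Gamma$ with finite image. Then $\rho$ is de Rham, and its periods lie in $L[u,t^{\pm1}]$. The next formula computes the non-commutative analogues of the Coates--Wiles homomorphisms. An arbitrary lift takes the place of the Coleman power series.

\begin{corollary}
Let $\alpha\in\varprojlim L_m^\times=\mathbb{F}_p((\varpi))^\times$, and let $U\in\Zp((Y))^\times$ be any lift of $\alpha$. Let $w\in\rho$ and $x\in L_n\otimes\DdR(\rho^*)=\operatorname{Hom}_{G_{L_n}}(\rho,\BdR)$, and write $x(w)=\Phi(u,t)\in L[u,t^{\pm1}]$. Then
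\[\Tr_{L_n/\Qp}\bigl[x,\exp^*((\kappa(\alpha)\otimes w)_n)\bigr]=\lim_{m\to\infty}\Tr_{L_m/\Qp}\res_{Y=\pi_m}\Bigl(\Phi(u_m,t_m)\frac{dU}U\Bigr).\]
\end{corollary}
\begin{proof}
The quotient $M_m(Y_m)/[p^\flat]^{1/p^m}$ lies in $1+\xi[p^\flat]^{-1}\At^+$. As in \eqref{eq:tm}, this gives $u_m(Y_m)\to u$. Hence $\Phi(u_m,t_m)(Y_m)\to\Phi(u,t)$ in $\BdR/\BdR^+$. Put $f=YU'/U\in\Zp[[Y]]$, whose values $f(Y_m)$ lie in $\At^+$. By Theorem \ref{thm:psi}(3) and Remark \ref{rmk:twist}, Theorem \ref{thm:erl} applies to $\kappa(\alpha)\otimes w$ with $R_m=\Phi(u_m,t_m)f$.
\end{proof}

\begin{example}
Let $A$ be an elliptic curve over $\Qp$ with good supersingular reduction and $a_p=0$. On $D=\Dcris(V_pA)$ one has $\varphi^2=-1/p$, so $\varphi^{-j_m}=(-p)^m\varphi$. The space $\calH(D)$ consists of the series $F=\sum c_iX^i\in D[[X]]$ with $c_{pi}=\varphi(c_i)$ and $|c_i|=O(\sqrt i)$. For such a series,
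\[\ev_n(F)=\lim_{m\to\infty}(-1)^m\Tr_{L_m/L_n}\Bigl(\frac{\zeta_{p^m}}{\pi_mZ_m'(\pi_m)}\sum_{i\geq0}c_{pi}\,\pi_m^i\Bigr).\]
By Theorems \ref{thm:cris} and \ref{thm:dual}, $\HIw^1(L,V_pA)$ is isomorphic to the space of those $F$ for which every $\ev_n(F)$ lies in the line $L_n\otimes\Fil^0D$. Under this isomorphism, $\ev_n(F)$ is the dual exponential of the $n$-th layer of the class.
\end{example}

\end{document}
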